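\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theor}{Theorem}[subsection]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lem}[theor]{Lemma}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{defi}[theor]{Definition}
\theoremstyle{remark}
\newtheorem{rems}[theor]{Remarks}
\numberwithin{equation}{section}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\LL}{{\mathbb L}}
\newcommand{\Hb}{{\mathbb H}}
\newcommand{\G}{{\mathbf G}}
\newcommand{\HH}{{\mathbf H}}
\newcommand{\TT}{{\mathbf T}}
\newcommand{\NN}{{\mathbf N}}
\newcommand{\MM}{{\mathbf M}}
\newcommand{\AAf}{{\mathbf A}_{\rm f}}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\Qpb}{\overline{\QQ}_p}
\newcommand{\E}{{\mathcal E}}
\newcommand{\Hc}{{\mathcal H}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\W}{{\mathcal W}}
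\newcommand{\OO}{{\mathcal O}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\h}{{\mathfrak h}}
\newcommand{\uu}{{\mathfrak u}}
\newcommand{\e}{{\mathrm e}}
\newcommand{\Sh}{{\rm Sh}}
\newcommand{\Gal}{{\rm Gal}}
\newcommand{\Fil}{{\rm Fil}}
\newcommand{\dR}{{\rm dR}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\begin{document}

\title[$p$-adic limits of special points]{The Andr\'e-Oort conjecture for $p$-adic limits of special points.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a subvariety of a Shimura variety which is approached generically by special points, for a non-archimedean absolute value, is weakly special. The points need not lie on the subvariety. For the trivial absolute value this is the Andr\'e-Oort conjecture, now a theorem. We treat the $p$-adic absolute values, with no assumption on the Shimura variety, on the prime $p$ or on the reduction of the points.
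\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}

\subsection{Special points near a subvariety.}
This paper extends the Andr\'e-Oort conjecture from the special points which lie on a subvariety to those which are merely close to it.

Let $(\G,X)$ be a Shimura datum, $K\subset\G(\AAf)$ a compact open subgroup and $S=\Sh_K(\G,X)_\CC$. A special subvariety $V$ of $S$ is uniformized by a component $X_\HH^+$ of a Shimura subdatum $(\HH,X_\HH)$. A decomposition $\HH^{\rm ad}=\HH_1\times\HH_2$ over $\QQ$ gives $X_\HH^+=X_1^+\times X_2^+$, and the images in $V$ of the sets $X_1^+\times\{h_2\}$ are called \emph{weakly special}. By \cite{Mo1} these are the totally geodesic subvarieties of $S$, and such a subvariety is special if and only if it contains a special point.

Klingler and Yafaev \cite{KY}, building on \cite{UY}, proved the following under the Generalized Riemann Hypothesis. The unconditional statement is due to Pila, Shankar and Tsimerman \cite{PST}.

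\begin{theor}[Andr\'e-Oort]\label{AO}
Let $Z\subset S$ be an irreducible subvariety containing a sequence of special points, no subsequence of which lies in a proper subvariety of $Z$. Then $Z$ is special.
\end{theor}

Fix a non-archimedean absolute value $|\cdot|$ on the field $\CC$, for which it is complete. The main examples are the trivial absolute value and those given by an isomorphism $\CC\simeq\CC_p$. Embed the Baily-Borel compactification of $S$ in a projective space over $\Qbar$. For points whose homogeneous coordinates have maximum absolute value $1$, put
$$d(x,y)=\max_{i,j}|x_iy_j-x_jy_i|,\qquad d(x,Z)=\inf_{z\in Z(\CC)}d(x,z).$$

\begin{defi}
A sequence $(x_n)$ of points of $S$ is \emph{generic} for an irreducible subvariety $Z$ if $d(x_n,Z)\to0$, and $\liminf d(x_n,Z')>0$ for every proper subvariety $Z'$ of $Z$.
\end{defi}

\subsection{The results.}
We prove:

\begin{theor}\label{main}
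Let $S$ be a Shimura variety and $Z\subset S$ an irreducible subvariety. If some sequence of special points of $S$ is generic for $Z$, then $Z$ is weakly special.
\end{theor}

For the trivial absolute value this is theorem~\ref{AO}. The new case is the one where $|p|<1$ for a prime $p$, so that $\Qpb\subset\CC_p\subset\CC$. Its proof uses neither theorem~\ref{AO} nor the GRH.

To state a more precise form in this case, suppose that $\G$ is adjoint, with Lie algebra $\g$. We call $K$ \emph{small} if $K=\prod_\ell K_\ell$ stabilizes $\Lambda\otimes\wh\ZZ$ for a lattice $\Lambda\subset\g$ and acts trivially on $\Lambda/\ell^2\Lambda$ for some prime $\ell\neq p$.

Let $x=[h,a]$ be a special point, $\TT$ the Mumford-Tate torus of $h$ and $\mu_h$ its Hodge cocharacter. Let $\nu$ be the product of the $\Gal(\Qpb/\QQ_p)$-conjugates of $\mu_h$, and $\NN\subset\TT$ the smallest $\QQ$-subtorus through which $\nu$ factors. Let $X_\NN$ be the fixed locus of $\NN(\RR)$ in the component of $X$ containing $h$. The image of $X_\NN\times\{a\}$ is a special subvariety $\B_x$ through $x$, which we call the \emph{basic hull} of $x$. On a modular curve, $\B_x$ is the point $x$ if the reduction is ordinary and the whole curve if it is supersingular.

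\begin{theor}\label{finite}
Let $S$ be a Shimura variety, $Z\subset S$ a subvariety and $\delta>0$. There exist $\epsilon>0$ and finitely many weakly special subvarieties $W_1,\dots,W_r\subset Z$ with the following property. For every special point $x$ with $d(x,Z)<\epsilon$ there is a point $z\in W_1\cup\dots\cup W_r$ with $d(x,z)<\delta$.

If $|p|<1$, $\G$ is adjoint and $K$ is small, one can moreover require $z\in\B_x$.
\end{theor}

The basic hull measures exactly how special points accumulate at $x$.

\begin{theor}\label{local}
Suppose that $|p|<1$, $\G$ is adjoint and $K$ is small. There is $\rho_0>0$ such that for every special point $x$ and every $0<\eta\le\rho_0$, the special points $x'$ with $d(x,x')<\eta$ form a Zariski dense subset of $\B_x$. They are all rational over one finite extension of $\QQ_p$.
\end{theor}

Call a special point \emph{isolated} if it is isolated in the set of special points for the distance $d$. In the setting of theorem~\ref{local} this means that $\B_x=\{x\}$.

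\begin{cor}\label{coro}
Suppose that $|p|<1$. For every subvariety $Z$ of a Shimura variety there is $\epsilon>0$ such that:
\begin{enumerate}
\item If $Z$ contains no weakly special subvariety of positive dimension, the special points $x$ with $d(x,Z)<\epsilon$ are all rational over one finite extension of $\QQ_p$.
\item The isolated special points $x$ with $d(x,Z)<\epsilon$ lie in finitely many special subvarieties contained in $Z$.
\end{enumerate}
\end{cor}

\begin{rems}
(a) One cannot replace ``weakly special'' by ``special'' in theorem~\ref{main}. If $\dim\B_x>0$, theorem~\ref{local} shows that no special point near $x$ is isolated. The closure of these points is then uncountable, so it contains non-special points.

(b) A Zariski dense sequence may converge $p$-adically to a point, so we do not obtain a new proof of theorem~\ref{AO}.

(c) We show that the variety $Z$ in theorem~\ref{main} is defined over $\Qpb$ when $|p|<1$. We do not decide whether it always contains a point of the $p$-adic closure of the set of special points.
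\end{rems}

\subsection{Earlier work.}
Theorem~\ref{AO} was obtained for $\mathcal A_g$ by Tsimerman \cite{Ts} before the general case; see \cite{KY,PST} for its history.

Tate and Voloch \cite{TV} conjectured that torsion points of a semi-abelian variety stay $p$-adically away from the subvarieties which do not contain them. Scanlon \cite{Sca} proved this over $\Qpb$. Habegger \cite{Ha} proved the analogue for ordinary special points on powers of the modular curve, and showed that it fails for supersingular ones. Qiu \cite{Qiu} treated the ordinary special points of Siegel varieties; see also the survey \cite{Vo}. At an ordinary point $\mu_h$ is defined over $\QQ_p$ and $\NN=\TT$, so these two theorems are cases of corollary~\ref{coro}(2).

Our concern is the set of \emph{all} special points, for which the Tate-Voloch statement is false. Their $p$-adic limits were described for the modular curve by Herrero, Menares and Rivera-Letelier \cite{HMR1,HMR2}, and studied for Shimura curves by Disegni \cite{Di}.

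Several of our tools come from earlier work. Playing Galois conjugates against Hecke correspondences is the method of \cite{EY,KY}, used with a fixed Frobenius in \cite{Mo2,Ya}. Passing to a limit in an ultrapower is Scanlon's idea. Norms coming from $p$-adic Hodge theory are used on Shimura varieties in \cite{PST}. Theorem~\ref{local} is what Rapoport-Zink uniformization \cite{RZ} suggests, although we use no integral model of $S$ with a moduli interpretation.

\subsection{Conventions.}
Subvarieties are closed and reduced. Shimura varieties carry their canonical models. Except in section~\ref{crit}, ``analytic'' means $p$-adic rigid analytic.

\subsection{Organization of the paper.}
Section~\ref{red} reduces theorems~\ref{main} and~\ref{finite} to theorem~\ref{ultra} and describes the strategy. Section~\ref{prel} contains preliminaries. Section~\ref{coord} constructs coordinates around special points and proves theorem~\ref{local}. Sections~\ref{retr} to~\ref{fin} prove theorem~\ref{ultra}.

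\section{Reduction and strategy.}\label{red}

\subsection{First reduction.}
Suppose that $|\cdot|$ is trivial on $\QQ$, hence on $\Qbar$. It then takes finitely many values on the $\Qbar$-span of the coefficients of a system of equations of $Z$. So a point of $S(\Qbar)$ close enough to $Z$ lies on $Z$, and theorems~\ref{main} and~\ref{finite} follow from theorem~\ref{AO}. \emph{From now on $|p|<1$.}

\subsection{Limits.}\label{limits}
From now on a \emph{sequence} is a family indexed by a set with an ultrafilter. Limits and the words ``almost all'' refer to this ultrafilter.

Let $k$ be $\Qpb$ or $\CC$. The bounded sequences form a valuation ring $\OO_k\supset k$ of the ultrapower of $k$, whose maximal ideal consists of the sequences tending to $0$. Let $\Omega_k$ be its residue field. The map $\OO_k\to\Omega_k$ has a section which is a $k$-algebra homomorphism: lift a transcendence basis and take the algebraic closure of the field it generates.

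Let $Y$ be a $k$-variety. A sequence in $Y(k)$ is \emph{bounded} if it defines a point of $Y(\OO_k)$; almost all its terms then lie in one affinoid. Its \emph{limit} is the resulting point $\xi\in Y(\Omega_k)$, and its \emph{$k$-limit variety} is the Zariski closure of $\xi$ over $k$. Thanks to the section, every point of $Y(\Omega_k)$ is a limit. In particular a bounded sequence in $S$ satisfies $d(x_n,Z)\to0$ if and only if $Z$ contains its $\CC$-limit variety.

A finite morphism preserves boundedness in both directions and maps limit varieties onto limit varieties.

\subsection{Second reduction.}\label{second}

\begin{theor}\label{ultra}
Suppose that $\G$ is adjoint and $K$ is small. Let $(x_n)$ be a sequence of special points.
\begin{itemize}
\item[(a)] The sequence is bounded, and its $\CC$-limit variety $W$ is weakly special and defined over $\Qpb$.
\item[(b)] For almost all $n$ there is $z_n\in W\cap\B_{x_n}$, with $d(x_n,z_n)\to0$.
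\end{itemize}
\end{theor}

\begin{prop}\label{imply}
Theorem~\ref{ultra} implies theorems~\ref{main} and~\ref{finite}.
\end{prop}

\begin{proof}
Any Shimura variety has a finite cover, obtained by shrinking the level, with a finite morphism to an adjoint Shimura variety of small level. Under these morphisms an irreducible subvariety is special, or weakly special, if and only if its image is. So (a) holds for every $S$.

In theorem~\ref{main}, choose a non-principal ultrafilter on the integers. Then $W\subset Z$ and a subsequence tends to $W$. Hence $W=Z$.

Suppose that theorem~\ref{finite} fails. For each pair $n=(\mathcal F,\epsilon)$, where $\mathcal F$ is a finite set of weakly special subvarieties of $Z$, choose a special point $x_n$ violating the conclusion for this pair. The pairs form a directed set, with $\mathcal F$ increasing and $\epsilon$ decreasing. Choose an ultrafilter containing its final segments. Then $W\subset Z$, so $W\in\mathcal F$ for almost all $n$. This contradicts $d(x_n,W)\to0$, or (b) for the last assertion.
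\end{proof}

\emph{From now on $\G$ is adjoint and $K$ is small.}

\subsection{Strategy.}
Let $F$ be a large finite extension of $\QQ_p$. Its Weil group moves each special point inside its Hecke orbit at $p$, and it preserves the limit variety over $\Qpb$. If the points have unbounded degree over $F$, we obtain in the limit infinitely many inclusions $W\subset T_qW$. These force $W$ to contain a Shimura variety as a factor.

To go on one has to project away from this factor. But the projection is only defined on the smallest special subvariety $V$ containing $W$, and the $x_n$ are not in $V$. This is the main difficulty. We attach to each $x_n$ a nearby point $y_n$ of $V$, by a construction canonical enough for $y_n$ to inherit the reciprocity law of $x_n$. The points $y_n$ need not be special, but they can be projected. The construction rests on coordinates of uniform radius around all special points, in which Hecke correspondences are linear.

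\section{Preliminaries.}\label{prel}

\subsection{Local systems.}
Let $\Sh=\Sh(\G,X)$ be the tower of all levels. The adjoint representation defines an \'etale local system of Lie algebras $\LL=(\Sh\times\g_{\QQ_p})/K$ on $S$. It is the $p$-adic realization of a variation of $\QQ$-Hodge structure $\LL_B$. Both carry a lattice deduced from $\Lambda$, and we give the fibres of $\LL$ the corresponding norm.

Let $\wt y\in\Sh(\Qpb)$ lie above $y$, let $g\in\G(\AAf)$ and let $y'\in S$ be the image of $\wt yg$. For a Galois element $\sigma$ fixing the reflex field we have isomorphisms
$$g_*:\LL_y\to\LL_{y'},\quad[\wt y,v]\mapsto[\wt yg,\Ad(g_p)^{-1}v],$$
$$\sigma_*:\LL_y\to\LL_{\sigma y},\quad[\wt y,v]\mapsto[\sigma\wt y,v].$$
Put $K_g=K\cap gKg^{-1}$ and let $\pi_1,\pi_2:\Sh_{K_g}\to S$ be the two projections of the Hecke correspondence. Then $g_*$ is the fibre, at the image of $\wt y$, of an isomorphism $\pi_1^*\LL\simeq\pi_2^*\LL$. This isomorphism comes from one of variations of Hodge structure. If $g\in\G(\QQ_p)$, the latter respects the lattices away from $p$.

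\subsection{The reciprocity law at $p$.}\label{recip}
The splitting fields of the $\QQ$-tori of $\G$ have bounded degree, so they all lie in one finite extension $F$ of $\QQ_p$. We are free to enlarge $F$. Let $\W_F$ be its Weil group and $I_F$ the inertia subgroup. An element $\sigma\in\W_F$ acts on $\overline{\mathbb F}_p$ as the $p^{\deg\sigma}$-th power. Let $u:\W_F\to F^*$ be the surjection of local class field theory which sends geometric Frobenius elements to uniformizers.

Let $x$ be a special point. By weak approximation \cite[theorem 7.8]{PR} it has a lift $\wt x=[h,a]$ with $a_p=1$. Let $\TT$, $\nu$ and $\NN$ be as in the introduction. By the definition of canonical models \cite[2.2]{De}, for $\sigma\in\W_F$,
\begin{equation}\label{rec}
\sigma\wt x=[h,r(\sigma)a]=\wt x\,r(\sigma),\qquad r(\sigma)={\rm Nm}_{F/\QQ_p}\,\mu(u(\sigma))\in\TT(\QQ_p).
\end{equation}
Here $\mu=\mu_h^{\pm1}$; the sign depends only on conventions and plays no role.

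Put $K_\TT=\TT(\AAf)\cap aKa^{-1}$. The $\sigma$ with $r(\sigma)\in\TT(\QQ)K_\TT$ form an open subgroup $\W_x$ of finite index in $\W_F$. We denote its fixed field by $F_x$. As $\TT(\RR)$ is compact and $K$ is neat, $\TT(\QQ)\cap K_\TT=1$. So on $\W_x$ there are homomorphisms $\gamma$ and $k$ with
$$r(\sigma)=\gamma_\sigma k_\sigma,\qquad\gamma_\sigma\in\TT(\QQ),\quad k_\sigma\in K_\TT.$$
Such a $\sigma$ fixes $x$, and it acts on $\LL_x=\g_{\QQ_p}$ by $\Ad(\gamma_\sigma^{-1}r(\sigma))$. Away from $p$ we have $\gamma_\sigma=k_\sigma^{-1}$. Hence $\gamma_\sigma$ is neat.

\begin{lem}\label{frob}
If $\deg\sigma=0$ then $\gamma_\sigma=1$. Otherwise $\gamma_\sigma$ generates a Zariski dense subgroup of $\NN$.
\end{lem}

\begin{proof}
Let $\alpha$ be a character of $\TT$. The algebraic number $\alpha(\gamma_\sigma)$ has absolute value $1$ at all places not above $p$. Its valuations above $p$ are the numbers $\deg\sigma\cdot\langle\tau\alpha,\nu\rangle$, $\tau\in\Gal(\Qbar/\QQ)$, up to a non-zero factor. By Kronecker's theorem and neatness, $\alpha(\gamma_\sigma)=1$ if and only if they all vanish. For $\deg\sigma\ne0$ this means that $\alpha$ is trivial on $\NN$.
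\end{proof}

\subsection{Special points are bounded.}
In the pre-abelian case the next statement follows from \cite{IM}.

\begin{prop}\label{bounded}
The special points lie in a finite union of affinoid subsets of $S$.
\end{prop}

\begin{proof}
Take $\ell\neq p$ as in the definition of a small level, and consider the $\ell$-adic analogue $\LL_\ell$ of $\LL$. Its monodromy group is pro-$\ell$. By lemma~\ref{frob}, inertia acts through a finite group on its fibre at a special point.

Apply \cite[theorem 6.5]{dJ} to a projective model of a component of the Baily-Borel compactification. Over a finite extension of $F$, with uniformizer $\varpi$, we obtain a projective alteration $\mathcal X$ which forms a strict semi-stable pair with the union of the special fibre and the preimage of the boundary. At a geometric point $s$ of the special fibre, let $t_i$ and $z_j$ be equations of the vertical and horizontal branches of this divisor, with $\prod t_i=\varpi$.

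By Abhyankar's lemma the local monodromy of $\LL_\ell$ at $s$ is generated by commuting elements $\exp M_i$ and $\exp N_j$, one for each branch. The linear relations between the $M_i$ and $N_j$ are locally constant along the strata (cf. \cite[1.7]{De2}). Thus only finitely many spaces of $\QQ$-linear relations occur. If a point of $\mathcal X$ above a special point specializes to $s$, finiteness of inertia gives
$$\sum_i v(t_i)M_i+\sum_j v(z_j)N_j=0,\qquad\sum_iv(t_i)=v(\varpi),$$
where $v$ is the valuation and the functions are evaluated at the point.

It is enough to bound the $v(z_j)$. The non-negative rational solutions of these equations are the rational points of a rational polyhedron. If it is unbounded, there is a relation $\sum a_jN_j=0$ with integers $a_j\geq0$ not all zero. The horizontal strata are flat, so the generic fibre contains a germ of curve along which $z_j$ vanishes to order $a_j$. It gives a map from a complex punctured disc to $S$ which tends to the boundary and has trivial monodromy. Such a map lifts to a bounded domain, so it extends across the puncture as a map to $S$. This is a contradiction.
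\end{proof}

\subsection{$p$-adic Hodge theory.}\label{hodge}
Let $U$ be a de Rham representation of an open subgroup of $\Gal(\Qpb/\QQ_p)$. We write $D(U)$ for the filtered $\Qpb$-space of vectors in $U\otimes B_\dR$ with open stabilizer. One has $D(U)=D_{\rm pst}(U)\otimes_{\QQ_p^{\rm nr}}\Qpb$. For $\sigma\in\W_F$ put
$$\Phi_\sigma=\varphi^{\deg\sigma}\otimes\sigma.$$
This is a $\sigma$-semilinear automorphism of $D(U)$, functorial in $U$ and compatible with tensor products.

\begin{defi}
The representation $U$ is \emph{$\Phi$-stable} if all the $\Phi_\sigma$ preserve the filtration of $D(U)$. A point $y\in S(\Qpb)$ is $\Phi$-stable if $\LL_y$ is.
\end{defi}

We use the following results. As usual, $t$ generates the kernel of $\theta:B_\dR^+\to\CC_p$.

\begin{itemize}
\item[(H1)] \cite[theorems 1.2 and 3.9]{LZ}. The local system $\LL$ is de Rham. It defines a filtered bundle with integrable connection $\E=D_\dR(\LL)$. The functor $D_\dR$ commutes with tensor products and pull-backs, and $\E_y=D(\LL_y)$.

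\item[(H2)] \cite[theorem 5.3.1]{DLLZ}. The filtered bundle with connection $\E$ is the one underlying $\LL_B$. The same holds for other representations, compatibly with tensor products, Hecke operators and morphisms of Shimura data. In particular $\Fil^{-1}=\E$, $\Fil^2=0$, the subalgebra $\Fil^0$ is parabolic with nilradical $\Fil^1$, and the Kodaira-Spencer map $T_S\to\E/\Fil^0$ is an isomorphism.

\item[(H3)] \cite[\S7]{Sch}. On the pro-\'etale site there is a $\mathbb B_\dR^+$-lattice $\mathbb M_0\subset\LL\otimes\mathbb B_\dR$ whose reduction modulo $\ker\theta$ is $\E\otimes\wh\OO$. Its fibre at $y\in S(\Qpb)$ is $\E_y\otimes B_\dR^+$.

\item[(H4)] Suppose that $\E$ has a horizontal basis on a closed polydisc in $S$. For $\Qpb$-points $y,y'$ of the concentric open polydisc, parallel transport $\E_y\to\E_{y'}$ commutes with the $\Phi_\sigma$.

Indeed, Shimizu \cite{Shi} proves that a de Rham $\ZZ_p$-local system on the rigid torus $\{|z_1|=\dots=|z_n|=1\}$ whose connection has a horizontal basis becomes horizontal semi-stable over a finite extension. After a translation our open polydisc lies in such a torus. The horizontal sections then have a form which is a $\varphi$-module and which specializes to $D_{\rm pst}$ at every point.

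\item[(H5)] Let $\W_F$ act through $u$ on an algebraic representation $U$ of ${\rm Res}_{F/\QQ_p}\G_m$. Then $U$ is a crystalline representation of $I_F$, and $\sigma\in\W_F$ acts on $(U\otimes B_{\rm cris})^{I_F}$ as $\varphi^{\deg\sigma}$. If $U^i\subset U\otimes F$ is the part of weight $-i$ for the tautological cocharacter, the $I_F$-invariants of $U^i\otimes_FB_\dR$ generate the lattice $U^i\otimes_Ft^iB_\dR^+$.

This is Lubin-Tate theory. It suffices to check it for the tensor generator $U=F$. Let $f$ be the residue degree of $F$ and $\chi$ the Lubin-Tate character of a uniformizer $\varpi$. Then $u(\sigma)=\chi(\sigma)\varpi^{-\deg\sigma/f}$, and $\varphi^f$ acts on $D_{\rm cris}(\chi)$ as $\varpi^{-1}$. The filtration jumps at $-1$ for the identity embedding of $F$ and at $0$ for the others.
\end{itemize}

We still write $g_*$ and $\sigma_*$ for the maps induced on the fibres of $\E$; the second one is semilinear. A \emph{grading element} of $\E_y$ is an element $m\in\Fil^0$ such that $\ad m$ acts on ${\rm gr}^i$ as multiplication by $i$. The grading elements form a coset of $\Fil^1$, and each of them determines the filtration.

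\section{Coordinates around a special point.}\label{coord}

Fix finitely many affinoids over $F$ which contain the special points, and a basis of $\E$ on each. This gives Galois invariant norms on the fibres of $\E$. \emph{In this section the constants $C\geq1$ and $\rho>0$ do not depend on the special point $x$.}

\subsection{The canonical grading.}
For a special point $x$ with a lift $\wt x=[h,a]$ put
$$m_x=[\wt x,-\Ad(a_p)^{-1}d\mu(1)]\in\LL_x\otimes F.$$
This does not depend on $(h,a)$. It is fixed by $\Gal(\Qpb/F_x)$, so it belongs to $\E_x$. Directly from the definition and (\ref{rec}), we have $g_*m_x=m_{x'}$ and $\sigma_*m_x=m_{\sigma x}$ for $\sigma\in\W_F$.

\begin{lem}\label{cm}
Take $a_p=1$. The element $m_x$ is a grading element of $\E_x$, and
$$\Phi_\sigma=r(\sigma)_*^{-1}\sigma_*\quad(\sigma\in\W_F),\qquad\Phi_\sigma=\Ad(\gamma_\sigma)\,\sigma_*\quad(\sigma\in\W_x).$$
In particular $\Phi_\sigma m_x=m_x$, and $x$ is $\Phi$-stable.
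\end{lem}

\begin{proof}
An open subgroup of $I_F$ acts on $\LL_x=\g_{\QQ_p}$ through $\Ad r$, so (H5) applies. Its last assertion shows that $m_x$ is a grading element. On $\g\otimes B_\dR$ both right-hand sides equal $\Ad r(\sigma)\otimes\sigma$. By (H5) this operator induces $\Phi_\sigma$ on $\E_x$.
\end{proof}

In $\LL_x\otimes F$ the element $m_x$ is not bounded as $x$ varies. It is essential for us that it is bounded in $\E_x$.

\begin{lem}\label{bounds}
There is $C$ such that $\|m_x\|\le C$ in $\E_x$, and $g_*:\E_x\to\E_{x'}$ has norm at most $C$ whenever $g_p\in K_p$.
\end{lem}

\begin{proof}
Cover our affinoids by finitely many affinoid perfectoid objects ${\rm Spa}(R,R^+)$ of the pro-\'etale site over $\CC_p$. We choose them so that the lattice of $\LL$ has a basis, and $\mathbb M_0$ has a basis lifting the chosen basis of $\E$. For some $N$, the matrices $A^{\pm1}$ relating these two bases have entries in $t^{-N}\mathbb B_\dR^+(R)$.

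Modulo $t^j$, an element of $\mathbb B_\dR^+(R)$ lies in $W(R^{\flat+})[1/p]$. So its values at the $\CC_p$-points form a bounded subset of the Banach algebra $B_\dR^+/t^j$. Moreover the topology induced on $t^{j-1}B_\dR^+/t^j\simeq\CC_p$ is the usual one. We deduce the following principle. Consider polynomials of bounded degree, with bounded coefficients in $F$, in values of the entries of $A^{\pm1}$. Those which belong to $B_\dR^+$ have bounded image under $\theta$.

If $g_p\in K_p$, then $g_*$ has an integral matrix in the bases of $\LL$. Its matrix in the bases of $\mathbb M_0$ consists of such polynomials, has entries in $B_\dR^+$, and reduces to the matrix of $g_*:\E_x\to\E_{x'}$. This gives the second bound.

Let $\g^i\subset\g_F=\LL_x\otimes F$ be the eigenspaces of $\ad m_x$. By (H3) and (H5) the fibre of $\mathbb M_0$ at $x$ is $\bigoplus_i\g^i\otimes_Ft^iB_\dR^+$. Hence $\g^{-1}\subset t\mathbb M_0$. All the elements of $m_x+\g^{-1}$ therefore lie in $\mathbb M_0$ and have the same image $m_x$ in $\E_x\otimes\CC_p$.

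As $x$ varies, the cosets $m_x+\g^{-1}\subset\g_F$ are conjugate under $\G(F)$, since $\G_F$ is split. The stabilizer of such a coset is a parabolic subgroup, hence is cocompact in $\G(F)$. So all these cosets meet a fixed compact subset of $\g_F$. We apply the principle to an element of the intersection.
\end{proof}

\subsection{Linearization of Hecke correspondences.}
Let $\uu_x\subset\E_x$ be the $(-1)$-eigenspace of $\ad m_x$, and $\uu_x(\rho)$ its closed ball of radius $\rho\in|p|^\QQ$. The map $w\mapsto\exp(\ad w)\Fil_x$ identifies $\uu_x$ with the open cell of a flag variety.

\begin{prop}\label{chart}
There are $\rho$, $C$ and, for every special point $x$, an analytic open immersion $\e_x:\uu_x(\rho)\to S$ with $\e_x(0)=x$ such that:
\begin{enumerate}
\item $\e_x$ is $C$-bi-Lipschitz, and its image contains the ball of radius $\rho/C$ around $x$.
\item The image lies in an open polydisc as in {\rm(H4)}, on which parallel transport has norm at most $C$.
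\item Transported to $x$, the filtration at $\e_x(w)$ is $\exp(\ad w)\Fil_x$.
\item $\sigma\e_x(w)=\e_{\sigma x}(\sigma_*w)$ for $\sigma\in\W_F$.
\end{enumerate}
\end{prop}

\begin{proof}
By proposition~\ref{bounded}, every special point is the centre of a polydisc of fixed radius, in \'etale coordinates taken from a finite list. On it the connection and the filtration are given by uniformly bounded power series. Cauchy's theorem gives a horizontal basis close to the chosen basis, on a smaller polydisc of fixed radius.

The projectors on the eigenspaces of $\ad m_x$ are fixed polynomials in $\ad m_x$, so they are bounded by lemma~\ref{bounds}. On a still smaller polydisc of fixed radius, the transported filtration therefore lies in the open cell and is given by a uniformly bounded power series with values in $\uu_x$. Its derivative at $x$ is the Kodaira-Spencer map, whose inverse is uniformly bounded. The inverse function theorem gives $\e_x$. Property (4) holds because (3) characterizes $\e_x(w)$.
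\end{proof}

\begin{lem}\label{continue}
Let $g\in\G(\AAf)$, let $x'$ be the image of $\wt xg$, and put
$$D_g=\uu_x(\rho)\cap g_*^{-1}\uu_{x'}(\rho).$$
There is an analytic map $s_g:D_g\to\Sh_{K_g}$, sending $0$ to the image of $\wt x$, with $\pi_1s_g=\e_x$ and $\pi_2s_g=\e_{x'}\circ g_*$.
\end{lem}

\begin{proof}
The intersection $D_g$ of two lattices is a polydisc. Pull back the finite \'etale cover $\pi_1$ to $D_g$, and let $D'$ be the connected component containing the image of $\wt x$. The isomorphism $\pi_1^*\E\simeq\pi_2^*\E$ is horizontal and filtered, and it maps $\uu_x$ to $\uu_{x'}$. By proposition~\ref{chart}(3) the two maps $\pi_2$ and $\e_{x'}\circ g_*$ from $D'$ to $S$ agree near this point. As $D'$ is smooth and connected, they agree everywhere. Thus $\pi_2$ is constant on the fibres of $D'\to D_g$.

On the other hand $\pi_2$ is injective on the fibre of $\pi_1$ over $[h',a']$ if $h'$ has trivial stabilizer in $\G(\QQ)$. As $\G$ is adjoint, this holds for very general $h'$. So $\pi_2$ is injective on the fibres over a dense Zariski open subset of $S$. Hence $D'\to D_g$ has degree one, and we take its inverse.
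\end{proof}

\subsection{$\Phi$-stable points.}

\begin{prop}\label{stable}
Let $x$ be special, with $\wt x$ and $r$ as in {\rm(\ref{rec})}. Let $y=\e_x(w)$ be a $\Phi$-stable point of $S(\Qpb)$.
\begin{enumerate}
\item The point $y$ lies in $\B_x$ and is rational over $F_x$.
\item There is a lift $\wt y\in\Sh(\Qpb)$ of $y$ such that, for all $\sigma\in\W_F$, the point $\wt y\,r(\sigma)$ lies above $\sigma y$ and $\Phi_\sigma=r(\sigma)_*^{-1}\sigma_*$ on $\E_y$.
\end{enumerate}
\end{prop}

\begin{proof}
The automorphism $\Phi_\sigma$ of $\E_x$ preserves $\uu_x$ and $\Fil_x$. By (H4) it also preserves $\exp(\ad w)\Fil_x$. Hence $\Phi_\sigma w=w$ for all $\sigma\in\W_F$.

(1) Let $\sigma\in\W_x$. As $w$ is algebraic, it is fixed by $\sigma_*^j$ for some $j\geq1$. By lemma~\ref{cm} it is fixed by $\Ad(\gamma_\sigma)^j$, hence by $\Ad(\gamma_\sigma)$ because $\gamma_\sigma$ is neat and semisimple. Therefore $\sigma_*w=w$ and $\sigma y=y$.

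Now take $\deg\sigma\ne0$ and $g=a^{-1}\gamma_\sigma a$. Then $\wt xg=\wt x$, so $g$ defines an automorphism of the completed local ring of $S$ at $x$. In the complex uniformization it is given by $\gamma_\sigma^{-1}$, so its fixed locus lies in $\B_x$ by lemma~\ref{frob}. In the coordinate $\e_x$ it is given by $\Ad(\gamma_\sigma)^{-1}$. Thus $\e_x$ maps the $\gamma_\sigma$-fixed subspace of $\uu_x$ into $\B_x$ near $0$, hence on the whole ball of radius $\rho$. In particular $y\in\B_x$.

(2) By lemma~\ref{cm} we have $r(\sigma)_*w=\sigma_*w$, which has norm at most $\rho$. So the disc $\Delta=\{\lambda w:|\lambda|\le1\}$ lies in $D_{r(\sigma)}$ for \emph{every} $\sigma\in\W_F$.

Finitely many of the maps $s_{r(\sigma)}$ define a map from $\Delta$ to the fibre product over $S$ of the $\Sh_{K_{r(\sigma)}}$. The image of $\Sh$ in this fibre product is open and closed and contains the image of $0$, so it contains the image of $\Delta$. By compactness of the fibre of $\Sh$ over $y$, there is a lift $\wt y$ lying above all the points $s_{r(\sigma)}(w)$. The image of $\wt y\,r(\sigma)$ in $S$ is
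$$\e_{\sigma x}(r(\sigma)_*w)=\e_{\sigma x}(\sigma_*w)=\sigma y.$$
Finally $r(\sigma)_*$, $\sigma_*$ and $\Phi_\sigma$ commute with parallel transport along $\Delta$. The formula for $\Phi_\sigma$ at $y$ thus follows from the one at $x$.
\end{proof}

\subsection{Proof of theorem~\ref{local}.}
Put $\rho_0=\rho/C$. Special points are $\Phi$-stable. By proposition~\ref{stable}(1), those within $\rho_0$ of $x$ lie in $\B_x$ and are rational over $F_x$. It remains to prove density.

Let $\MM$ be the centralizer of $\NN$ in $\G$. The group $\MM(\RR)^+$ is transitive on $X_\NN$. As $\MM$ is unirational, the closure of $\MM(\QQ)$ in $\MM(\RR)\times\MM(\QQ_p)$ is open. Hence the special points
$$x_q=[qh,a],\qquad q\in\MM(\QQ)\cap\MM(\RR)^+\cap K_p,$$
are Zariski dense in $\B_x$.

Let $\sigma\in\W_x$. The element $q$ commutes with $\gamma_\sigma$, hence with the components of $k_\sigma$ away from $p$. Therefore $qr(\sigma)q^{-1}\in\gamma_\sigma\, aKa^{-1}$. Since $\gamma_\sigma$ fixes $qh$, formula (\ref{rec}) gives $\sigma x_q=x_q$. So the $x_q$ lie in $S(F_x)$, and by proposition~\ref{bounded} they lie in a compact set.

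For any small $\eta'$, some ball of radius $\eta'$ thus contains a set $\Sigma_0$ of points $x_q$ which is Zariski dense in $\B_x$. Fix $x_0\in\Sigma_0$. It has a lift with $\wt x_0g=\wt x$ and $g_p\in K_p$. By lemmas~\ref{bounds} and~\ref{continue}, the map $\e_x\circ g_*\circ\e_{x_0}^{-1}$ is a branch of a Hecke correspondence defined on $\Sigma_0$. It sends $\Sigma_0$ to special points within $C^3\eta'$ of $x$. As Hecke correspondences are finite, the Zariski closure of these points has dimension at least $\dim\B_x$. It is therefore $\B_x$. \qed

\section{Retraction to a special subvariety.}\label{retr}

\subsection{Notations.}\label{notV}
Let $V\subset S$ be a special subvariety. Choose a Shimura subdatum $(\HH,X_\HH)$ defining it, with $\HH$ the generic Mumford-Tate group. There is a connected component $\wh V$ of a Shimura variety for this datum and a finite morphism $\iota:\wh V\to S$ with image $V$.

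Let $\HH_1,\dots,\HH_s$ be the $\QQ$-simple factors of $\HH^{\rm ad}$. Shrinking the level of $\wh V$, we have a finite \'etale morphism
$$\wh V\longrightarrow S_1\times\dots\times S_s,$$
where $S_i=\Gamma_i\backslash X_i^+$ is a connected Shimura variety of neat level for $\HH_i$.

Write $\h={\rm Lie}\,\HH=\mathfrak z\oplus\h_1\oplus\dots\oplus\h_s$, and $\g=\h\oplus\h^\perp$ for the Killing form. We obtain direct summands $\Hb$, $\Hb_i$ of $\iota^*\LL$ and $\Hc$, $\Hc_i$ of $\iota^*\E$. The local system $\Hb_i$ comes from $S_i$. By (H2) the Kodaira-Spencer map identifies $T_{\wh V}$ with $\Hc/\Fil^0\Hc$. Moreover the grading elements of $\E_{\iota v}$ which lie in $\Hc_v$ are the sums
\begin{equation}\label{sum}
m_0(v)+m_1+\dots+m_s.
\end{equation}
Here $m_0$ is a fixed horizontal section of the centre of $\Hc$, and $m_i$ is any grading element of $\Hc_{i,v}$.

\subsection{The retraction.}

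\begin{prop}\label{retract}
Let $(x_n)$ be a sequence of special points with $d(x_n,V)\to0$. There is a bounded sequence $(y_n)$ in $\wh V(\Qpb)$ such that $d(x_n,\iota y_n)\to0$ and $\iota y_n$ is $\Phi$-stable for almost all $n$.
\end{prop}

\begin{proof}
By section~\ref{limits} there is a bounded sequence $(v_n)$ in $\wh V(\Qpb)$ with $d(x_n,\iota v_n)\to0$. We drop the index $n$. Write $\iota v=\e_x(w_0)$, with $w_0=o(1)$. A polydisc $\Delta\subset\wh V$ of fixed radius around $v$ is mapped into the image of $\e_x$. We identify the fibres of $\E$ over this image with $\E_x$ by parallel transport.

The projector on $\Hc$ is horizontal, so it becomes a bounded projector $P$ of $\E_x$. It preserves $\Fil_y$ for all $y\in\Delta$. It comes from an endomorphism of the Galois representation $\LL_{\iota v}$, so it commutes with the $\Phi_\sigma$ by (H4). Therefore
$$m'=P(m_x)$$
is bounded and fixed by all the $\Phi_\sigma$.

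The element $\exp(\ad w_0)m_x$ is a grading element for $\Fil_v$. The coset of grading elements meets $\Hc_v$, so it is stable under $P$. Hence $m'=m''+o(1)$, where $m''\in\Hc_v$ is a grading element for $\Fil_v$.

Consider the bounded analytic section $y\mapsto m'\bmod\Fil^0_y$ of $\Hc/\Fil^0\Hc$ over $\Delta$. The section defined in the same way by $m''$ vanishes at $v$, and its derivative there is the Kodaira-Spencer isomorphism up to sign. The two sections differ by $o(1)$. By Hensel's lemma there is $y\in\Delta(\Qpb)$, at distance $o(1)$ from $v$, with $m'\in\Fil_y^0$.

Now $\ad m'$ preserves $\Fil_y$ and acts on ${\rm gr}^i_y$ as $i+o(1)$. The discs $|\lambda-j|\le|p|^2$, for $j\in\{-1,0,1\}$, are disjoint and Galois invariant. So $\Fil^i_y$ is the sum of the generalized eigenspaces of $\ad m'$ whose eigenvalue lies in one of these discs with $j\geq i$. This description involves only $m'$ and the Lie bracket. Hence the $\Phi_\sigma$ preserve $\Fil_y$, and $\iota y$ is $\Phi$-stable by (H4).
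\end{proof}

\section{A geometric criterion.}\label{crit}

\subsection{Notations.}\label{notA}
Let $S'=\Gamma\backslash X'^+$ be the product of a non-empty set of the $S_i$, and let $\HH'$, $\h'$, $\Hb'$ be the corresponding products and sums. Let $A$ be the group of $\QQ$-automorphisms of $\HH'$ which preserve $X'^+$. It contains $\HH'(\QQ)^+$ with finite index. The graph of $q\in A$ defines a finite correspondence $T_q$ on $S'$, which is defined over $\Qbar$ and depends only on $\Gamma q\Gamma$.

We say that $W'\subset S'$ \emph{has the factor} $S_i$ if it is the product of $S_i$ with a subvariety of the product of the other factors.

\subsection{The criterion.}
The following is a variant of the criteria of \cite{EY} and \cite[section 7]{KY}.

\begin{prop}\label{criterion}
Let $W'\subset S'$ be an irreducible Hodge generic subvariety which has none of the factors $S_i$. Then $W'\subset T_qW'$ for only finitely many double cosets $\Gamma q\Gamma\subset A$.
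\end{prop}

\begin{proof}
Let $Y$ be an irreducible complex analytic component of the preimage of $W'$ in $X'^+$. If $W'\subset T_qW'$, some element of $\Gamma q\Gamma$ stabilizes $Y$. Let $\Theta$ be the stabilizer of $Y$ in $\HH'(\QQ)^+$ and $\Gamma_Y=\Theta\cap\Gamma$. It is enough to show that $[\Theta:\Gamma_Y]$ is finite.

Let $\HH''$ be the product of the factors on which $W'$ is not constant. A Hodge generic point has trivial stabilizer in the rational points of an adjoint group, so $\Theta\subset\HH''(\QQ)$. We may assume that $\dim W'>0$. By the monodromy theorem of Andr\'e and Deligne (\cite{An}, \cite[\S3]{Mo1}), the group $\Gamma_Y$ is Zariski dense in $\HH''$.

Let $L$ be the neutral component of the closure of $\Theta$ in $\HH''(\RR)$. Its Lie algebra is normalized by $\Gamma_Y$, so it is an ideal. As $\Theta\cap L$ is dense in $L$, this ideal is defined over $\QQ$. If it were non-zero, $Y$ would be stable under some $\HH_i(\RR)^+$ and $W'$ would have the factor $S_i$. Hence $\Theta$ is discrete.

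A smooth Hodge generic point of $Y$ therefore has a neighbourhood in $Y$ whose $\Theta$-translates are disjoint. They all have the same positive volume. The volume of $\Gamma_Y\backslash Y$ is that of $W'$, which is finite \cite{Mu}. So $[\Theta:\Gamma_Y]$ is finite.
\end{proof}

\section{Hecke correspondences of prescribed size.}\label{size}

A Hecke relation survives in the limit only if its degree is bounded. We must therefore find Galois conjugates at a Hecke distance which is large but controlled.

\subsection{An intermediate value lemma.}
Let $\mathcal P$ be the $\Qpb$-span of the finitely many characters
$$b\mapsto\prod_{\tau:F\to\Qpb}\tau(b)^{n_\tau},\qquad n_\tau\in\{-1,0,1\},$$
of $F^*$. As $\mu$ has weights $-1,0,1$ on $\g$, the matrix coefficients of $\Ad r(\sigma)^{-1}$, viewed as functions of $u(\sigma)$, lie in $\mathcal P$.

\begin{lem}\label{ivt}
There is $c>1$, depending only on $F$, with the following property. If $f$ is a matrix with entries in $\mathcal P$ and $0<\|f(1)\|\le\lambda<\sup\|f\|$, there is $b\in F^*$ with $\lambda<\|f(b)\|\le c\lambda$.
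\end{lem}

\begin{proof}
Put $U_j=1+p^{-j}\OO_F$ for $j<0$, and $U_j=\{b:|p|^j\le|b|\le|p|^{-j}\}$ for $j\geq0$. We claim that
$$\sup_{U_{j+1}}|f|\le c\sup_{U_j}|f|\qquad(f\in\mathcal P,\ j\in\ZZ).$$
The lemma follows by taking the least $j$ with $\sup_{U_j}\|f\|>\lambda$.

For $j=0$ the claim is the equivalence of two norms on the finite-dimensional space $\mathcal P$. This space is invariant under translation, and $U_{j+1}=U_jU_1$ and $U_j=U_jU_0$ for $j\ge0$. The claim follows for all $j\geq0$.

For $j<0$ multiply $f$ by ${\rm Nm}_{F/\QQ_p}$, which has absolute value $1$ on $U_0$. We get a polynomial function of bounded degree on the $\QQ_p$-vector space $F$. For such functions the sup norms on $\OO_F$ and on $p\OO_F$ are equivalent. An affine change of variable gives the claim.
\end{proof}

\subsection{Conjugates of a $\Phi$-stable point.}
We keep the notations of sections~\ref{notV} and~\ref{notA}. We enlarge $F$ so that $\wh V$, the $S_i$ and the morphisms between them are defined over $F$.

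The lattice of $\iota^*\LL_B$, pulled back to $X_\HH^+$, induces a lattice $\Lambda'\subset\h'$. Let $A_p\subset A$ be the stabilizer of $\Lambda'[1/p]$, and let $\|q\|$ be the operator norm relative to $\Lambda'\otimes\ZZ_p$. This norm is bounded on each double coset of $\Gamma$.

Conversely, the $q\in A_p$ of bounded norm lie in finitely many double cosets. Indeed $q$ preserves the Killing form, so $\det q=\pm1$ and only finitely many lattices $q\Lambda'$ occur. The stabilizer of $\Lambda'$ is commensurable with $\Gamma$.

\begin{prop}\label{hecke}
Let $y\in\wh V(\Qpb)$ have image $y'\in S'$. Suppose that $\iota y$ is $\Phi$-stable and lies in the image of $\e_x$ for a special point $x$. There are elements $q_\sigma\in A_p$, for $\sigma\in\W_F$, such that:
\begin{enumerate}
\item $\sigma y'\in T_{q_\sigma}y'$.
\item If $1\le\lambda<\sup_\sigma\|q_\sigma\|$, then $\lambda<\|q_\sigma\|\le c\lambda$ for some $\sigma$.
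\end{enumerate}
\end{prop}

\begin{proof}
Take the lift $\wt y$ of $\iota y$ given by proposition~\ref{stable}(2). On $\E_{\iota y}$ we have $r(\sigma)_*^{-1}\sigma_*=\Phi_\sigma$, and this map preserves $D(\Hb'_y)$ by functoriality. As $D(\Hb'_y)$ spans $\Hb'_y\otimes B_\dR$, it follows that
$$r(\sigma)_*\Hb'_y=\sigma_*\Hb'_y=\Hb'_{\sigma y}.$$

The map $r(\sigma)_*$ comes from an isomorphism of fibres of $\LL_B$ which respects the brackets, the Hodge structures and the lattices away from $p$. Choose points of $X^+_\HH$ above $y$ and $\sigma y$. They identify the Betti realizations of $\Hb'_y$ and $\Hb'_{\sigma y}$ with $\h'$. The restriction of $r(\sigma)_*$ becomes an automorphism $q_\sigma$ of $\h'$ which sends the image in $X'^+$ of the first point to that of the second. Thus $q_\sigma\in A_p$ and (1) holds.

In the trivializations of $\LL$ given by $\wt y$ and $\wt y\,r(\sigma)$, the number $\|q_\sigma\|$ is the norm of the restriction of $\Ad r(\sigma)^{-1}$ to a subspace of $\g_{\QQ_p}$ which does not depend on $\sigma$. So (2) follows from lemma~\ref{ivt}.
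\end{proof}

\section{End of the proof.}\label{fin}

Let $(x_n)$ be a sequence of special points. It is bounded by proposition~\ref{bounded}.

\subsection{The limit variety over $\Qpb$.}

\begin{prop}\label{overQp}
The $\Qpb$-limit variety of $(x_n)$ is weakly special.
\end{prop}

\begin{proof}
Let $V$ be the smallest special subvariety containing it, and let $(y_n)$ be given by proposition~\ref{retract}. The image of $(y_n)$ in $S_1\times\dots\times S_s$ has a Hodge generic $\Qpb$-limit variety. Write it as $S^\circ\times W'$, where $S^\circ$ is a product of some of the $S_i$, and $W'$ lies in the product $S'$ of the others and has none of them as a factor. It is enough to show that $W'$ is a point, so we may assume that $\dim S'>0$.

The variety $W'$ is the limit variety of the images $y_n'\in S'$. Let $\xi'$ be their limit. Enlarge $F$ so that $W'$ is defined over $F$ and proposition~\ref{hecke} applies; the points $\iota y_n$ remain $\Phi$-stable. We obtain elements $q_{n,\sigma}\in A_p$.

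Suppose that $\sup_\sigma\|q_{n,\sigma}\|\to\infty$, and fix $\lambda\geq1$. For almost all $n$ there is $\sigma_n\in\W_F$ with $\lambda<\|q_{n,\sigma_n}\|\le c\lambda$. Almost all the $q_{n,\sigma_n}$ then lie in one double coset $\Gamma q\Gamma$, with $\|q\|>\lambda$.

The sequence $(\sigma_n)$ defines an automorphism $\boldsymbol\sigma$ of $\Omega_{\Qpb}$ over $F$, and in the limit $\boldsymbol\sigma\xi'\in T_q\xi'$. Since $W'$ is geometrically irreducible and defined over $F$, the point $\boldsymbol\sigma\xi'$ is again a generic point of $W'$. Hence $W'\subset T_qW'$. As $\lambda$ is arbitrary, this contradicts proposition~\ref{criterion}.

The norms $\|q_{n,\sigma}\|$ are therefore bounded uniformly in $\sigma$ and in almost all $n$. By proposition~\ref{hecke}(1), the number of conjugates of $y'_n$ over $F$ is bounded. So almost all $y_n'$ are rational over one finite extension $F'$ of $F$. As $F'$ is locally compact, $\xi'$ belongs to $S'(F')$ and $W'$ is a point.
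\end{proof}

\subsection{The limit variety over $\CC$.}

\begin{prop}\label{overC}
The $\CC$-limit variety $W$ of $(x_n)$ is weakly special.
\end{prop}

\begin{proof}
Consider the special points $(x_{n_1},\dots,x_{n_j})$ of $S^j$, with the ultrafilter which computes the iterated limit $\lim_{n_1}\cdots\lim_{n_j}$. We claim that their $\CC$-limit variety is $W^j$.

Work on an affine open set containing the limit of $(x_n)$. Modulo the ideal of $W^j$, a function $f$ not vanishing on $W^j$ can be written $\sum a_i\otimes b_i$, where the $b_i$ are linearly independent on $W$ and $a_1$ does not vanish on $W^{j-1}$. The map $b\mapsto\lim|b(x_n)|$ is a norm on the span of the $b_i$. As $\CC$ is complete, it is equivalent to the sup norm in this basis. So $\lim_{n_j}|f|$ is at least a positive constant times $|a_1(x_{n_1},\dots,x_{n_{j-1}})|$. The claim follows by induction.

By proposition~\ref{overQp}, the smallest subvariety $W_j$ of $S^j$ defined over $\Qpb$ and containing $W^j$ is weakly special. If $W$ is defined over a field of transcendence degree $e$ over $\Qpb$, then
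$$\dim W_j\le j\dim W+e.$$
The projection $W_{j+1}\to W_j$ is dominant. Its fibres have dimension $\dim W_{j+1}-\dim W_j$ over a dense open set defined over $\Qpb$, and this set contains a point $v$ of $W^j$. The fibre over $v$ contains $\{v\}\times W$. Hence $\dim W_{j+1}-\dim W_j\geq\dim W$, with equality for some $j$.

For this $j$, the variety $\{v\}\times W$ is an irreducible component of $W_{j+1}\cap(\{v\}\times S)$. It is therefore totally geodesic, and so is $W$.
\end{proof}

\subsection{Proof of theorem~\ref{ultra}.}
Let $V$ be the smallest special subvariety containing $W$, and take $(y_n)$ as in proposition~\ref{retract}. Let $\wh W\subset\wh V$ be its $\CC$-limit variety, so that $\iota\wh W=W$. The image of $\wh W$ in $\prod S_i$ is weakly special and Hodge generic. It is thus of the form $S^\circ\times\{z\}\subset S^\circ\times S'$ for a partition of the factors. Write $(y_n^\circ,y_n')$ for the image of $y_n$. Then $y_n'\to z$.

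As $(y_n)$ is bounded, the \'etale map $\wh V\to S^\circ\times S'$ has uniformly Lipschitz sections $\psi_n$ through $y_n$, defined on balls of fixed radius. For $n$ and $n'$ in a suitable set of the ultrafilter, the point
$$y_{n,n'}=\psi_n(y_n^\circ,y'_{n'})$$
is defined, and $\iota y_{n,n'}$ lies in the image of $\e_{x_n}$.

By (\ref{sum}), a point $\iota v$ is $\Phi$-stable if and only if the $\Phi_\sigma$ fix $m_0(v)$ and all the $\Hb_{i,v}$ are $\Phi$-stable. The first condition passes from $y_n$ to $y_{n,n'}$ by (H4). The condition on $\Hb_{i,v}$ depends only on the image of $v$ in $S_i$, which for $y_{n,n'}$ is that of $y_n$ or that of $y_{n'}$. Hence $\iota y_{n,n'}$ is $\Phi$-stable. By proposition~\ref{stable}(1) it lies in the closed set $\B_{x_n}\cap S(F_{x_n})$.

Taking the limit in $n'$, we obtain
$$z_n:=\iota\psi_n(y_n^\circ,z)\in\B_{x_n}\cap S(F_{x_n}).$$
In particular $z$, and with it $W$, is defined over $\Qpb$. This completes the proof of (a).

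The sequence $\psi_n(y_n^\circ,z)$ has the same limit as $(y_n)$. Almost all its terms lie in one irreducible component of the preimage of $S^\circ\times\{z\}$. This component contains $\wh W$ and has the same dimension, so it is $\wh W$. Thus $z_n\in W$ and $d(x_n,z_n)\to0$, which is (b). \qed

\subsection{Proof of corollary~\ref{coro}.}
Arguing as in proposition~\ref{imply}, it suffices to prove two statements about a sequence $(x_n)$ of special points with $\CC$-limit variety $W$:
\begin{itemize}
\item[(i)] If $W$ is a point, almost all $x_n$ are rational over one finite extension of $\QQ_p$.
\item[(ii)] If the $x_n$ are isolated, almost all of them lie in $W$, which is then special.
\end{itemize}
Suppose first that $\G$ is adjoint and $K$ is small. In (i), almost all $x_n$ lie within $\rho_0$ of one of them, and theorem~\ref{local} applies. In (ii), theorem~\ref{local} gives $\B_{x_n}=\{x_n\}$, so $x_n=z_n\in W$ by theorem~\ref{ultra}(b).

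Both statements pass along the finite morphisms used in section~\ref{second}. These morphisms change degrees over $\QQ_p$ by bounded factors. They are open for the $p$-adic topology and have finite fibres, so they preserve isolation in both directions. Finally, if the images of the $x_n$ lie in the image of $W$, then almost all $x_n$ lie in one irreducible component of its preimage. This component contains $W$ and has the same dimension, so it equals $W$. \qed

\end{document}
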